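\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem*{theor}{Theorem}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cr}{Cr}

\title[Thompson's groups on compact manifolds.]{Thompson's group $F$ has no faithful analytic or volume preserving action on a compact manifold.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Thompson's groups, wreath products, fixed points, Lyapunov exponents, Cremona groups.}

\begin{document}

\begin{abstract}
We study $C^1$-actions of Thompson's groups $F$ and $T$ on compact connected manifolds of arbitrary dimension. We use a displacement argument for wreath products, resembling one that McCarthy, and later Guelman and Liousse, used for Baumslag-Solitar groups. It gives an alternative: either certain commutators fix the support of a stationary measure, or distances are distorted at a definite exponential rate.

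Together with the higher rank Oseledets theorem, this shows that $[F,F]$ always has a global fixed point, and that it fixes pointwise the support of every invariant probability measure. Hence every real analytic or volume preserving action of $F$ is abelian, and every such action of $T$ is trivial. The counting lemma used in the proof also shows that $F$ embeds in no Cremona group.
\end{abstract}

\maketitle

\section{Introduction and statements}

In 1965, Richard Thompson introduced the group $F$ of increasing piecewise linear homeomorphisms of $[0,1]$ with finitely many breakpoints, all dyadic, and with slopes in $2^{\ZZ}$. He also introduced its analogue $T$ on the circle. Both groups are finitely presented, and $F$ is the stabilizer of $0$ in $T$. The groups $T$ and $F'=[F,F]$ are simple, $F/F'\cong\ZZ^2$, and $F'$ consists of the elements of $F$ that are the identity near $0$ and $1$ (see \cite{CFP}).

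In 1987, Ghys and Sergiescu (\cite{GS}) made $T$ act faithfully on the circle by $C^\infty$-diffeomorphisms. They also proved that every non-trivial $C^2$-action of $T$ on the circle is semi-conjugate to the standard one. No faithful action of $F$ on the circle is real analytic (see \cite{Gh}), and none preserves length. This raises the following question.

\medskip
\emph{Is there a compact manifold, of any dimension, on which $F$ or $T$ acts faithfully by real analytic diffeomorphisms, or by volume preserving diffeomorphisms?}
\medskip

To our knowledge this question was open. We show that the answer is no in both cases.

The known obstructions to such actions are of two kinds. Some need low dimension, or periodic points forced by the topology, as in the work of Farb and Shalen (\cite{FS}) and of Franks and Handel (\cite{FH}). Those that hold in high dimension use strong rigidity properties of the group. This is the case for the examples of Fisher and Silberman (\cite{FiS}) and for the work on Zimmer's conjecture (\cite{BFH}, \cite{BDZ}, \cite{ABZ}, and very recently \cite{PT}), all of which concern Kazhdan groups. Thompson's groups have the Haagerup property (\cite{Fa}), so these results do not reach them.

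For actions on general spaces, Dudko and Medynets (\cite{DM}) proved that non-trivial ergodic probability measure preserving actions of $F'$ are essentially free. Le Boudec and Matte Bon (\cite{LM}) proved that a non-trivial minimal action of $T$ on a compact space is topologically free or factors onto the circle. In both statements the free case remains, and it does occur. We will see that it cannot occur inside a $C^1$-action.

\medskip

Our proof shares a step with an argument of Guelman and Liousse (\cite{GL}), which builds on Bonatti (\cite{Bon}) and McCarthy (\cite{Mc}). Suppose that $hfh^{-1}=f^n$. Near suitable fixed points, this relation forces the displacement of $f$ to change by a factor close to $n$ under conjugation by $h$. But a conjugation cannot change displacements by more than its derivative allows. So either the displacement is zero or $Dh$ is large, and an independent upper bound on $Dh$ concludes.

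We also bound the effect of a conjugation on displacements, and we state the result as an alternative like theirs, with a wreath product in place of the Baumslag-Solitar group. Here the exponential change of displacement comes from a counting lemma. That lemma uses Bochert's trick of taking the commutator of two elements whose supports meet in one point (\cite{Boc}), and an entropy count in the spirit of Ledrappier (\cite{Le}). The upper bound comes from a direction in the common kernel of all Lyapunov functionals, an idea that we take from \cite{BDZ}. The outcome can be viewed as a dynamical version of Gruenberg's theorem that $H\wr\ZZ$ is residually finite only if $H$ is abelian (\cite{Gr}).

\medskip

\noindent{\bf Definitions.} We write $[s,t]=sts^{-1}t^{-1}$ and $\Gamma'=[\Gamma,\Gamma]$.

A \emph{wreath pair} in a group is a pair $(\Sigma,h)$, where $\Sigma$ is a finite subset containing the identity and the subgroups $h^l\langle\Sigma\rangle h^{-l}$, $l\in\ZZ$, commute pairwise.

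As in \cite{CFLM}, a group $\Gamma$ has \emph{commuting $\ZZ$-conjugates} if every finite subset $\Sigma\ni 1$ belongs to a wreath pair $(\Sigma,h)$ in $\Gamma$.

\smallskip

The group $F'$ has this property. Indeed, $\Sigma$ is supported in some $[a,b]\subset(0,1)$, and one can take any $h\in F'$ with $h(a)>b$. The groups of compactly supported homeomorphisms or $C^r$-diffeomorphisms of $\RR^n$, viewed as abstract groups, are other examples.

\medskip

\noindent{\bf Notations.} Throughout, $M$ is a compact connected Riemannian manifold of dimension $d\geq1$, possibly with boundary. For $g\in\Diff^1(M)$ and $x\in M$, we set
$$\cL(g,x)=\sup_{y\neq x}\left|\log\frac{\dist(gx,gy)}{\dist(x,y)}\right| .$$
This is a bounded Borel function of $x$, and $\cL(gg',x)\leq\cL(g,g'x)+\cL(g',x)$.

Let $(\Sigma_1,h_1),\dots,(\Sigma_k,h_k)$ be wreath pairs in $\Diff^1(M)$ such that the groups $G_i=\langle\Sigma_i,h_i\rangle$ commute pairwise. We call this a \emph{wreath system of rank $k$}, and we attach to it the following objects.

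\begin{itemize}
\item The finite sets $C_i=\{[s,t]:s,t\in\Sigma_i\}$, and their sets of common fixed points $\Fix(C_i)$.

\item The space $\Omega=\Sigma_1^\ZZ\times\dots\times\Sigma_k^\ZZ$, with coordinates $\omega_{i,l}$. The left shift on the $i$-th factor is $\theta_i$.

\item The commuting homeomorphisms $S_i(\omega,x)=(\theta_i\omega,\,h_i^{-1}\omega_{i,0}\,x)$ of $\Omega\times M$. For $n\in\ZZ^k$ we write
$$S^n(\omega,x)=S_1^{n_1}\cdots S_k^{n_k}(\omega,x)=(\theta^n\omega,\,w(n,\omega)x).$$
Here $w(n,\omega)$ is a product of $k$ commuting diffeomorphisms. The $i$-th one lies in $G_i$ and depends only on $n_i$ and on the $i$-th factor of $\omega$.
\end{itemize}

Let $\mathcal F$ be the $\sigma$-algebra generated by $x$ and the $\omega_{i,l}$ with $l<0$. A probability measure $\nu$ on $\Omega\times M$ is \emph{admissible} if the $\omega_{i,l}$ with $l\geq0$ are uniformly distributed, mutually independent, and jointly independent of $\mathcal F$. It is \emph{stationary} if it is admissible and invariant under every $S_i$. For such a measure we set
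$$\psi(n)=\int\cL(w(n,\omega),x)\,d\nu(\omega,x).$$

\medskip

We first prove that in large rank there is a direction with no exponential distortion.

\begin{theo}\label{Th1}
Consider a wreath system of rank $k>d$ and a stationary measure $\nu$ that is ergodic for the action of $\ZZ^k$. There are an index $i$ and a sequence $n(j)\in\ZZ^k$, $j\geq 0$, whose $i$-th coordinate is $j$, such that $\psi(n(j))/j\to0$.
\end{theo}

The displacement argument gives an estimate in the opposite direction.

\begin{theo}\label{Th2}
Consider a wreath system of any rank and a stationary measure $\nu$, with projection $\mu$ to $M$. Let $i$ be an index, $q=|\Sigma_i|$ and $\kappa=1-\mu(\Fix(C_i))$. Let $n(j)\in\ZZ^k$ be a sequence whose $i$-th coordinate is $j$. Then either
\begin{enumerate}
\item the support of $\mu$ is contained in $\Fix(C_i)$, or
\item $\displaystyle\limsup_{j\to\infty}\frac{\psi(n(j))}{j}\geq\frac{\kappa^2}{288\,qd}>0$.
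\end{enumerate}
\end{theo}

Comparing the two, we obtain our main result.

\begin{theo}\label{Th3}
Let $\Gamma$ be a group with commuting $\ZZ$-conjugates, acting on $M$ by $C^1$-diffeomorphisms.

{\bf 1.} Every non-empty compact invariant set contains a point fixed by $\Gamma'$.

{\bf 2.} The support of every invariant Borel probability measure is fixed pointwise by $\Gamma'$.
\end{theo}

\begin{coro}\label{cor1}
Suppose moreover that the action is real analytic, or that it preserves a probability measure of full support (for instance a volume). Then $\Gamma'$ acts trivially.

In particular, every real analytic or volume preserving $C^1$-action of $F$ on $M$ factors through $\ZZ^2$, and every such action of $T$ is trivial.
\end{coro}

Compactness is needed: the cotangent lift of the action of \cite{GS} is a faithful area preserving action of $T$ on the open annulus. For arbitrary $C^1$-actions we get:

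\begin{coro}\label{cor2}
For any $C^1$-action of $F$ on $M$, the group $F'$ acts trivially on every minimal set, and $F$ preserves a probability measure.

For any $C^1$-action of $T$ on $M$, every minimal set is a fixed point or has a continuous equivariant map onto the standard circle.
\end{coro}

The counting lemma also applies to the Cremona group $\Cr_d(K)$ of birational maps of affine $d$-space over a field $K$. Cornulier (\cite{Co}) showed that its finitely generated subgroups have solvable word problem, which does not exclude $F$. He also showed that it is sofic, by reduction to finite fields. Using the same reduction, we prove:

\begin{theo}\label{Th4}
Let $K$ be any field and $d\geq1$. If $(\Sigma,h)$ is a wreath pair in $\Cr_d(K)$, then the elements of $\Sigma$ commute. Hence $\Cr_d(K)$ contains neither $F$ nor any wreath product $H\wr\ZZ$ with $H$ non-abelian.
\end{theo}

\section{Proof of Theorem \ref{Th1}.}

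We first compare $\cL$ with its infinitesimal version. Set
$$\ell(g,x)=\log\max\big(\|D_xg\|,\|(D_xg)^{-1}\|\big)\geq0,\qquad
\varphi(n)=\int\ell(w(n,\omega),x)\,d\nu .$$
Since $\nu$ is invariant, $\varphi$ and $\psi$ are subadditive on $\ZZ^k$. So the limits $\bar\varphi(n)=\lim_p\varphi(pn)/p$ and $\bar\psi(n)=\lim_p\psi(pn)/p$ exist.

\begin{lemm}\label{compare}
For every $n\in\ZZ^k$, one has $\bar\psi(n)\leq\bar\varphi(n)$.
\end{lemm}

\noindent{\bf Proof.} Let $D$ be the diameter of $M$. As $\omega$ varies, the maps $w(n,\omega)^{\pm1}$ form a finite set of $C^1$-diffeomorphisms. By uniform continuity of their derivatives, there is $\rho\in(0,D]$ such that each map $g$ of this set satisfies
\begin{equation}\label{local}
\dist(gx,gy)\leq e^{\ell(g,x)+1}\dist(x,y)\quad\text{whenever }\dist(x,y)<\rho .
\end{equation}

Fix $(\omega,x)$ and $p\geq1$. Put $g_a=w(n,\theta^{an}\omega)$, $x_0=x$ and $x_{a+1}=g_ax_a$. Put also
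$$g=g_{p-1}\cdots g_0=w(pn,\omega),\qquad B=\sum_{a=0}^{p-1}\big(\ell(g_a,x_a)+1\big).$$
If $\dist(x,y)<\rho e^{-B}$, we can apply \eqref{local} at each of the $p$ steps, and we get $\dist(gx,gy)\leq e^B\dist(x,y)$. Otherwise, $\dist(gx,gy)\leq D\leq (D/\rho)e^B\dist(x,y)$.

Since $\ell(g_a^{-1},x_{a+1})=\ell(g_a,x_a)$, the same bounds hold for $g^{-1}$ at the point $gx$. Thus $\cL(g,x)\leq B+\log(D/\rho)$.

Integrating, dividing by $p$ and letting $p\to\infty$, we get $\bar\psi(n)\leq\varphi(n)+1$. This holds for every vector. Applied to $pn$, it gives $p\bar\psi(n)\leq\varphi(pn)+1$, and the lemma follows. \hfill$\square$

\medskip

We use the higher rank Oseledets theorem in the following form (see \cite{BRW}).

\begin{theor}
Let $\ZZ^k$ act ergodically on a standard probability space, preserving the measure. Let $A(n,z)\in GL(d,\RR)$ be a measurable cocycle such that $A(n,\cdot)^{\pm1}$ is bounded for each $n$. There are linear forms $\chi_1,\dots,\chi_r$ on $\RR^k$, with $r\leq d$, such that for every $n\in\ZZ^k$ the Lyapunov exponents of $(A(pn,z))_{p\geq0}$ are almost everywhere the numbers $\chi_1(n),\dots,\chi_r(n)$.
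\end{theor}

\noindent{\bf End of the proof of Theorem \ref{Th1}.} Apply this to $D_xw(n,\omega)$, written in a measurable orthonormal frame. By bounded convergence, $\bar\varphi(n)=\max_a|\chi_a(n)|$.

As $k>d\geq r$, the forms $\chi_a$ vanish on a common vector $v\neq0$. We normalize it so that $\|v\|_\infty=v_i=1$ for some index $i$. Let $n(j)$ be the vector of integer parts of the coordinates of $jv$. Its $i$-th coordinate is $j$, and $\|n(j)-jv\|_\infty<1$. By Lemma \ref{compare}, there is a constant $c_1$ such that $\bar\psi(n(j))\leq c_1$ for all $j$. By subadditivity, there is a constant $c_2$ such that $\psi(n)\leq c_2\|n\|_\infty$ for all $n$.

Fix $b\geq1$, and let $p$ be the integer part of $j/b$. Then $\|n(j)-p\,n(b)\|_\infty\leq b+p+1$, so that
$$\psi(n(j))\leq\psi(p\,n(b))+c_2(b+p+1).$$
Hence $\limsup_j\psi(n(j))/j\leq(c_1+c_2)/b$. We conclude by letting $b\to\infty$. \hfill$\square$

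\section{Proof of Theorem \ref{Th2}.}

\subsection{A counting lemma.} \

Let $\Sigma$ be a set with $q\geq2$ elements. Let $\Phi$ be a map from $\Sigma^m$ to a set with at most $N$ elements. Words are written $\xi=(\xi_0,\dots,\xi_{m-1})$, and we put $I_j=\{j+1,\dots,m-1\}$.

\smallskip

\noindent{\bf Definition.} Let $J\subset I_j$. The position $j$ is \emph{$J$-free} for $\xi$ if, for every $s\in\Sigma$, there is a word $\xi'$ such that
$$\Phi(\xi')=\Phi(\xi),\qquad \xi'_j=s,\qquad \xi'_l=\xi_l\ \text{ for all } l\notin J\cup\{j\}.$$
It is \emph{free} for $\xi$ if, for some $J\subset I_j$, it is both $J$-free and $(I_j\setminus J)$-free.

\begin{lemm}\label{count}
If $\xi$ is uniformly distributed in $\Sigma^m$, then
$$\sum_{j=0}^{m-1}\mathbb P(j\text{ is not free for }\xi)\leq4q\log N .$$
\end{lemm}

\noindent{\bf Proof.} Let $p(j,J)$ be the probability that $j$ is not $J$-free, and let $\mathrm H$ denote Shannon entropy. Fix $E\subset\{0,\dots,m-1\}$, with complement $E^c$. By the chain rule,
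$$|E|\log q-\log N\leq \mathrm H(\xi_E\mid\xi_{E^c},\Phi)=\sum_{j\in E}\mathrm H(\xi_j\mid\xi_{E^c},\xi_0,\dots,\xi_{j-1},\Phi).$$
In the $j$-th term, we condition on $\Phi(\xi)$ and on the letters outside $(E\cap I_j)\cup\{j\}$. These data determine whether $j$ is $(E\cap I_j)$-free. When it is not, they leave at most $q-1$ values for $\xi_j$. Since $\log q-\log(q-1)\geq1/q$, the $j$-th term is at most $\log q-p(j,E\cap I_j)/q$. Therefore
$$\sum_{j\in E}p(j,E\cap I_j)\leq q\log N .$$

Let $\bar p_j$ be the mean of $p(j,J)$ over all $J\subset I_j$. Averaging the last inequality over all $E$ gives $\sum_j\bar p_j\leq2q\log N$.

For each $J$, the probability that $j$ is not free is at most $p(j,J)+p(j,I_j\setminus J)$. Averaging over $J$, we see that it is at most $2\bar p_j$. \hfill$\square$

\medskip

Now let $(\Sigma,h)$ be a wreath pair in some group. For $\xi\in\Sigma^m$ and $0\leq j\leq m$, set
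\begin{equation}\label{word}
W_j(\xi)=h^{-1}\xi_{j-1}\cdots h^{-1}\xi_1\,h^{-1}\xi_0=h^{-j}\prod_{l<j}h^l\xi_lh^{-l}.
\end{equation}
The factors of the last product commute. We write $W=W_m$.

\begin{lemm}\label{isolate}
Suppose that $j$ is free for $\xi$, and let $s,t\in\Sigma$. There are words $\xi^1,\dots,\xi^4$ with $\Phi(\xi^a)=\Phi(\xi)$ such that the elements
$$u=W(\xi^1)^{-1}W(\xi^2),\qquad u'=W(\xi^3)^{-1}W(\xi^4)$$
satisfy $\ W_j(\xi)\,[u,u']\,W_j(\xi)^{-1}=[s,t]$.
\end{lemm}

\noindent{\bf Proof.} Let $J$ be as in the definition of a free position. Using that $j$ is $J$-free, choose $\xi^1,\xi^2$ with $j$-th letters $1$ and $s$. Using that $j$ is $(I_j\setminus J)$-free, choose $\xi^3,\xi^4$ with $j$-th letters $1$ and $t$.

Put $H_l=h^l\langle\Sigma\rangle h^{-l}$. By \eqref{word},
$$u\in h^jsh^{-j}\prod_{l\in J}H_l,\qquad u'\in h^jth^{-j}\prod_{l\in I_j\setminus J}H_l .$$
The only index that occurs in both expressions is $j$, so $[u,u']=h^j[s,t]h^{-j}$. This element commutes with $H_l$ for $l<j$. By \eqref{word} again, its conjugate by $W_j(\xi)$ is $[s,t]$. \hfill$\square$

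\subsection{Displacement of a commutator.}

\begin{lemm}\label{displace}
Let $x\in M$, $L\geq1$, and let $g_1,\dots,g_4\in\Diff^1(M)$ satisfy $\cL(g_a,x)\leq\log L$. Suppose that the four points $g_ax$ lie in a set of diameter at most $\delta$. Then $u=g_1^{-1}g_2$ and $u'=g_3^{-1}g_4$ satisfy
$$\dist([u,u']x,x)\leq4L^7\delta .$$
\end{lemm}

\noindent{\bf Proof.} For every $y\in M$,
$$\dist(uy,x)\leq L\dist(g_2y,g_1x)\leq L^2\dist(y,x)+L\delta .$$
By symmetry, the same bound holds for $u^{-1}$, $u'$ and $u'^{-1}$. We apply it four times, starting from $y=x$, and obtain $(L+L^3+L^5+L^7)\delta$. \hfill$\square$

\subsection{End of the proof of Theorem \ref{Th2}.} \

If $\kappa=0$ we are in case (1), because $\Fix(C_i)$ is closed. So we assume $\kappa>0$, and then $q\geq2$. We may also assume that $\beta=\limsup_j\psi(n(j))/j$ is finite. Write $(\Sigma,h)=(\Sigma_i,h_i)$ and
$$\Delta(y)=\max_{s,t\in\Sigma}\dist([s,t]y,y),$$
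so that $\kappa=\mu\{\Delta>0\}$.

Fix $\alpha>0$ and an integer $m\geq 1$. Set $L=e^{\alpha m}$ and $\delta=L^{-9}$. Choose a partition of $M$ into at most $c_M\delta^{-d}$ Borel cells of diameter at most $\delta$, where $c_M$ depends only on $M$.

Split a point $(\omega,x)$ into the word $\xi=(\omega_{i,0},\dots,\omega_{i,m-1})$ and the rest $\eta$, which consists of $x$ and all other coordinates. Since $\nu$ is admissible, $\xi$ is uniformly distributed and independent of $\eta$. For $0\leq j\leq m$ we have
$$w(n(j),\omega)=\gamma_j\,W_j(\xi),$$
where $\gamma_j$ depends only on $\eta$ and commutes with $G_i$.

For fixed $\eta$, we define $\Phi$ on $\Sigma^m$ as follows. If $\cL(\gamma_mW(\xi),x)\leq\log L$, then $\Phi(\xi)$ is the cell containing $\gamma_mW(\xi)x$. Otherwise $\Phi(\xi)$ is an extra symbol $*$. This map takes at most $N=1+c_M\delta^{-d}$ values.

\medskip

\emph{We first bound the displacement along the random orbit.} Let $j<m$ and $g=w(n(j),\omega)$. Suppose that
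\begin{itemize}
\item[(a)] $j$ is free for $\xi$,
\item[(b)] $\Phi(\xi)\neq*$,
\item[(c)] $\cL(g,x)\leq\log L$.
\end{itemize}
Given $s,t\in\Sigma$, take $\xi^1,\dots,\xi^4$, $u$ and $u'$ from Lemma \ref{isolate}. By (b), the maps $g_a=\gamma_mW(\xi^a)$ satisfy the hypotheses of Lemma \ref{displace}. Moreover $u=g_1^{-1}g_2$ and $u'=g_3^{-1}g_4$. So $[u,u']$ moves $x$ by at most $4L^7\delta$.

As $\gamma_j$ commutes with $G_i$, we have $g[u,u']g^{-1}=[s,t]$. By (c), this conjugation multiplies the displacement by at most $L$:
$$\dist([s,t]gx,gx)=\dist(g[u,u']x,gx)\leq4L^8\delta=4e^{-\alpha m}.$$
Thus (a), (b) and (c) imply $\Delta(gx)\leq4e^{-\alpha m}$.

\medskip

\emph{We now estimate the probability that one of the conditions fails.} The point $gx$ is the second coordinate of $S^{n(j)}(\omega,x)$, so its law is $\mu$. We bound the failure of (b) and (c) by Markov's inequality. This gives, for every $j<m$,
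$$\mu\{\Delta>4e^{-\alpha m}\}\leq\nu(j\text{ is not free})+\frac{\psi(n(m))+\psi(n(j))}{\alpha m}.$$
We average over $j$ and apply Lemma \ref{count} for each fixed $\eta$:
$$\mu\{\Delta>4e^{-\alpha m}\}\leq\frac{4q\log N}{m}+\frac{2}{\alpha m}\max_{j\leq m}\psi(n(j)).$$
As $m\to\infty$, we have $(\log N)/m\to9d\alpha$, and the left side tends to $\kappa$. Hence
$$\kappa\leq36\,qd\,\alpha+\frac{2\beta}{\alpha}.$$
The choice $\alpha=\kappa/(72\,qd)$ gives $\kappa^2\leq288\,qd\,\beta$. \hfill$\square$

\section{Proof of Theorem \ref{Th3}.}

\begin{prop}\label{system}
Consider a wreath system of rank $k=d+1$, and let $Y=\bigcup_i\Fix(C_i)$. Every non-empty compact set invariant under all the $G_i$ meets $Y$. Every probability measure invariant under all the $G_i$ gives full mass to $Y$.
\end{prop}

\noindent{\bf Proof.} Let $X$ be a non-empty compact invariant set. The admissible measures on $\Omega\times X$ form a non-empty compact convex set. Each $S_i$ maps this set into itself. Indeed, after applying $S_i$, the point and the coordinates of negative index are functions of $\mathcal F$ and $\omega_{i,0}$, and the coordinates of non-negative index are the remaining ones. By the Markov-Kakutani theorem, the set $\mathcal S$ of stationary measures on $\Omega\times X$ is non-empty. It is compact and convex.

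\smallskip

\emph{Every extreme point $\nu$ of $\mathcal S$ is ergodic.} Let $S=S_1\cdots S_k$. The $\sigma$-algebra $S^{-p}\mathcal F$ is generated by $x$ and the $\omega_{i,l}$ with $l<p$. These $\sigma$-algebras increase and generate the Borel sets. So, if $E$ is a $\ZZ^k$-invariant set, there are $E_p\in\mathcal F$ such that
$$\nu(E\triangle E_p)=\nu(E\triangle S^{-p}E_p)\longrightarrow0 .$$
Hence $E$ belongs to $\mathcal F$ up to a null set. If $0<\nu(E)<1$, the normalized restrictions of $\nu$ to $E$ and to its complement are therefore stationary. This contradicts extremality.

\smallskip

Let $\nu$ be an extreme point. Theorem \ref{Th1} gives an index $i$ and a sequence for which case (2) of Theorem \ref{Th2} fails. So $\nu$ is supported in $\Omega\times Y$. This is a closed convex condition on measures, and by the Krein-Milman theorem it holds for all $\nu\in\mathcal S$. In particular $X\cap Y\neq\emptyset$.

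Finally, let $\mu$ be an invariant probability measure, and take $X=M$. The product of the uniform Bernoulli measure on $\Omega$ with $\mu$ is stationary. Hence $\mu(Y)=1$. \hfill$\square$

\medskip

\noindent{\bf End of the proof of Theorem \ref{Th3}.} The image of $\Gamma$ has commuting $\ZZ$-conjugates, so we may assume $\Gamma\subset\Diff^1(M)$.

Let $\Sigma\ni1$ be a finite subset of $\Gamma$, and let $C_\Sigma=\{[s,t]:s,t\in\Sigma\}$. Choose $h$ such that $(\Sigma,h)$ is a wreath pair. Then choose $g$ such that $(\Sigma\cup\{h\},g)$ is a wreath pair. Any $d+1$ of the pairs $(g^p\Sigma g^{-p},g^phg^{-p})$, $p\in\ZZ$, form a wreath system. The corresponding fixed sets are the $g^p\Fix(C_\Sigma)$.

\smallskip

\noindent{\bf Item 1.} Let $X$ be a non-empty compact invariant set. By Proposition \ref{system}, it meets some $g^p\Fix(C_\Sigma)$. Being invariant, it meets $\Fix(C_\Sigma)$. The compact sets $X\cap\Fix(C_\Sigma)$ decrease as $\Sigma$ increases, so they have a common point. This point is fixed by every commutator of $\Gamma$.

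\smallskip

\noindent{\bf Item 2.} Let $\mu$ be an invariant probability measure. The sets $A_p=M\setminus g^p\Fix(C_\Sigma)$ all have the same measure. By Proposition \ref{system}, almost every point lies in at most $d$ of them. Thus $b\,\mu(A_0)=\sum_{p=1}^b\mu(A_p)\leq d$ for every $b$, and $\mu(A_0)=0$. So the closed set $\Fix(C_\Sigma)$ contains the support of $\mu$, for every $\Sigma$. \hfill$\square$

\section{Proof of Corollaries \ref{cor1} and \ref{cor2}.}

We need an elementary fact about linear representations.

\begin{lemm}\label{linear}
If $\Gamma$ has commuting $\ZZ$-conjugates, every finite dimensional linear representation of $\Gamma'$ is trivial.
\end{lemm}

\noindent{\bf Proof.} Let $s,t\in\Gamma$ and let $(\{1,s,t\},h)$ be a wreath pair. Then $[s,t]=[[s,h],[t,h^2]]$, so $\Gamma'$ is perfect. It is therefore enough to show that every representation $\pi$ of $\Gamma'$ has abelian image.

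Take now $s,t\in\Gamma'$, and $h$ as before. We may assume $h\in\Gamma'$. Indeed, if $(\{1,s,t,h\},g)$ is a wreath pair, then $[h,g]^l$ and $h^l$ conjugate $s$ and $t$ in the same way, and we can replace $h$ by $[h,g]$.

Put $s_l=\pi(h^lsh^{-l})$ and $t_l=\pi(h^lth^{-l})$. If $s_0$ and $t_0$ do not commute, then $s_lt_p-t_ps_l$ is non-zero exactly when $l=p$. The infinitely many matrices $s_l$ are then linearly independent, which is impossible. \hfill$\square$

\medskip

\noindent{\bf Proof of Corollary \ref{cor1}.} The case of a measure of full support is item 2 of Theorem \ref{Th3}.

Suppose that the action is analytic. By item 1, $\Gamma'$ fixes a point $x$. For every $r$, it acts linearly on the space of $r$-jets of functions at $x$, and this action is trivial by Lemma \ref{linear}. So each element of $\Gamma'$ has the Taylor series of the identity at $x$. Since $M$ is connected, it is the identity.

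For $F$ and $T$, we apply this to $\Gamma=F'$. This group is perfect, so it acts trivially. Since $T$ is simple and contains $F'$, an action of $T$ is then trivial. \hfill$\square$

\medskip

\noindent{\bf Proof of Corollary \ref{cor2}.} Let $X$ be a minimal set for $F$. The set $X\cap\Fix(F')$ is closed and $F$-invariant, and it is non-empty by Theorem \ref{Th3}. So it equals $X$. Then $F$ acts on $X$ through $\ZZ^2$, and it preserves a probability measure on $X$.

\smallskip

Now let $X$ be a minimal set for $T$. For $z$ in the circle $\mathbb S^1$, let $T_z$ be the subgroup of elements of $T$ that are the identity near $z$. Thus $T_0=F'$.

\emph{If $z\neq z'$, then $T_z$ and $T_{z'}$ generate $T$.} Indeed, let $g\in T$ be the identity on some open arc. The orbits of $T_z$ in $\mathbb S^1\setminus\{z\}$ are dense, so some $f\in T_z$ sends $z'$ into this arc. Then $f^{-1}gf\in T_{z'}$. The elements $g$ of this kind generate a non-trivial normal subgroup, which is $T$. This proves the claim.

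Consider the set
$$Z=\{(x,z)\in X\times\mathbb S^1:\ T_z\text{ fixes }x\}.$$
It is invariant, and it is non-empty by Theorem \ref{Th3}. It is closed, because an element of $T_z$ belongs to $T_{z'}$ for all $z'$ near $z$. By minimality, $Z$ projects onto $X$.

If two points of $Z$ lie over the same $x$, then $T$ fixes $x$ by the claim, and $X=\{x\}$. Otherwise $Z$ is the graph of an equivariant map $X\to\mathbb S^1$. This map is continuous since $Z$ is compact, and it is onto since $T$ acts minimally on $\mathbb S^1$. \hfill$\square$

\section{Proof of Theorem \ref{Th4}.}

Suppose that $c=[s,t]\neq1$ for some $s,t\in\Sigma$. We may assume $\Sigma=\{1,s,t\}$. Let $R\subset K$ be a finitely generated ring containing the coefficients of $s^{\pm1},t^{\pm1},h^{\pm1}$. The group $G=\langle s,t,h\rangle$ then consists of birational maps of the integral $R$-scheme $\mathbb A=\mathbb A^d_R$.

Let $\FF$ be a field which is an $R$-algebra, and let $x\in\mathbb A(\FF)=\FF^d$. We say that $g\in G$ is \emph{regular at $x$} if it is represented by an open immersion $U\to\mathbb A$ with $x\in U(\FF)$. The point $gx\in\FF^d$ is then well defined, because $\mathbb A$ is integral and separated. In this case $g^{-1}$ is regular at $gx$, and $g'g$ is regular at $x$ whenever $g'$ is regular at $gx$. So the elements that are regular at $x$ and fix it form a subgroup $G_x$. Moreover $gG_xg^{-1}=G_{gx}$ when $g$ is regular at $x$.

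Choose a non-zero polynomial $P\in R[X_1,\dots,X_d]$, of degree $D$, such that on the open set $U=\{P\neq0\}$:
\begin{itemize}
\item the maps $h^{-1}\sigma$, $\sigma\in\Sigma$, and $c$ are open immersions;
\item $c$ has no fixed point.
\end{itemize}
The second condition can be met since the fixed locus of $c$ is a proper closed subset of its domain.

Let $r$ be a non-zero coefficient of $P$. The finitely generated ring $R[1/r]$ has a finite residue field. Let $\FF$ be a finite extension of it, with $Q$ elements. The polynomial $P$ is non-zero over $\FF$, so $U(\FF)$ misses a proportion at most $D/Q$ of $\FF^d$.

Each $h^{-1}\sigma$ is injective on $U(\FF)$. We extend it to a permutation $\pi_\sigma$ of $\FF^d$. Choose $x\in\FF^d$ and $\xi\in\Sigma^m$ uniformly and independently. Put $x_0=x$ and $x_{j+1}=\pi_{\xi_j}x_j$. Every $x_j$ is uniformly distributed.

For fixed $x$, let $\Phi(\xi)=x_m$ if $x_0,\dots,x_{m-1}$ all lie in $U(\FF)$, and $\Phi(\xi)=*$ otherwise. In the first case, each $W_j(\xi)$ is regular at $x$ and sends it to $x_j$. The probability of the second case is at most $mD/Q$.

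Suppose that $\Phi(\xi)\neq*$ and that some position $j$ is free for $\xi$. The elements $u,u'$ of Lemma \ref{isolate} belong to $G_x$. Hence $c\in G_{x_j}$, which is impossible since $x_j\in U(\FF)$.

So, when $\Phi(\xi)\neq*$, no position is free. Lemma \ref{count} then gives
$$m\Big(1-\frac{mD}{Q}\Big)\leq12\log(Q^d+1).$$
This is false for $m=\lfloor\sqrt Q\rfloor$ and $Q$ large. Therefore $c=1$.

Finally, $F$ and the groups $H\wr\ZZ$ with $H$ non-abelian contain wreath pairs with non-commuting elements in $\Sigma$. So they do not embed in $\Cr_d(K)$. \hfill$\square$

\begin{thebibliography}{CFLM}

\bibitem[ABZ]{ABZ} J. An, A. Brown, Z. Zhang, \emph{Zimmer's conjecture for non-split semisimple Lie groups}, arXiv:2411.13858.

\bibitem[Boc]{Boc} A. Bochert, \emph{Ueber die Zahl der verschiedenen Werthe, die eine Function gegebener Buchstaben durch Vertauschung derselben erlangen kann}, Math. Ann. 33 (1889).

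\bibitem[Bon]{Bon} C. Bonatti, \emph{Un point fixe commun pour des diff\'eomorphismes commutants de $S^2$}, Ann. of Math. 129 (1989).

\bibitem[BDZ]{BDZ} A. Brown, D. Damjanovi\'c, Z. Zhang, \emph{$C^1$ actions on manifolds by lattices in Lie groups}, Compos. Math. 158 (2022).

\bibitem[BFH]{BFH} A. Brown, D. Fisher, S. Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. 196 (2022).

\bibitem[BRW]{BRW} A. Brown, F. Rodriguez Hertz, Z. Wang, \emph{Smooth ergodic theory of $\ZZ^d$-actions}, J. Mod. Dyn. 19 (2023).

\bibitem[CFLM]{CFLM} C. Campagnolo, F. Fournier-Facio, Y. Lodha, M. Moraschini, \emph{Displacement techniques in bounded cohomology}, arXiv preprint (2024).

\bibitem[CFP]{CFP} J. Cannon, W. Floyd, W. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996).

\bibitem[Co]{Co} Y. Cornulier, \emph{Sofic profile and computability of Cremona groups}, Michigan Math. J. 62 (2013).

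\bibitem[DM]{DM} A. Dudko, K. Medynets, \emph{Finite factor representations of Higman-Thompson groups}, Groups Geom. Dyn. 8 (2014).

\bibitem[FS]{FS} B. Farb, P. Shalen, \emph{Real-analytic actions of lattices}, Invent. Math. 135 (1999).

\bibitem[Fa]{Fa} D. Farley, \emph{Proper isometric actions of Thompson's groups on Hilbert space}, Int. Math. Res. Not. (2003).

\bibitem[FiS]{FiS} D. Fisher, L. Silberman, \emph{Groups not acting on manifolds}, Int. Math. Res. Not. (2008).

\bibitem[FH]{FH} J. Franks, M. Handel, \emph{Some virtually abelian subgroups of the group of analytic symplectic diffeomorphisms of a surface}, J. Mod. Dyn. 7 (2013).

\bibitem[Gh]{Gh} \'E. Ghys, \emph{Groups acting on the circle}, Enseign. Math. 47 (2001).

\bibitem[GS]{GS} \'E. Ghys, V. Sergiescu, \emph{Sur un groupe remarquable de diff\'eomorphismes du cercle}, Comment. Math. Helv. 62 (1987).

\bibitem[Gr]{Gr} K. Gruenberg, \emph{Residual properties of infinite soluble groups}, Proc. London Math. Soc. 7 (1957).

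\bibitem[GL]{GL} N. Guelman, I. Liousse, \emph{Any Baumslag-Solitar action on surfaces with a pseudo-Anosov element has a finite orbit}, arXiv preprint (2017).

\bibitem[LM]{LM} A. Le Boudec, N. Matte Bon, \emph{Subgroup dynamics and $C^*$-simplicity of groups of homeomorphisms}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[Le]{Le} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, Lecture Notes in Math. 1186 (1986).

\bibitem[Mc]{Mc} A. McCarthy, \emph{Rigidity of trivial actions of abelian-by-cyclic groups}, Proc. Amer. Math. Soc. 138 (2010).

\bibitem[PT]{PT} \emph{Groups with Property (T) and the Zimmer program}, arXiv:2612.17293.

\end{thebibliography}

\end{document}
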